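\documentclass[11pt]{amsart}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbb I}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathsf d}
\newcommand{\vphi}{\varphi}

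\begin{document}

\title[Noncommutative prime averages near $L_1$]
{Noncommutative ergodic averages along the primes:\\ the endpoint $L\log\log^*L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be a trace-preserving automorphism of a semifinite von Neumann
algebra, and let $A_N(x)$ be the mean of $\gamma^p(x)$ over the primes
$p\le N$. Hong and Wang proved a maximal inequality and bilaterally almost
uniform convergence for these averages on $L_r$, $1<r<\infty$. We prove a
weak type maximal inequality and bilaterally almost uniform convergence on the
Orlicz class $L(\log\log^*L)^\alpha$ for every $\alpha>1$, where $\log^*$ is the
inverse of the tower function. In the commutative case we can take $\alpha=1$;
there the largest class previously known was $L(\log L)^2\log\log L$. The
threshold is sharp: for every $\alpha<1$ the averages can diverge almost
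everywhere, already for an ergodic rotation.

The maximal inequality does not use the circle method. A sieve majorant reduces
it to a sum of martingales with different periods. We encode a weak type bound
for that sum in one noncommutative polynomial, whose trace can be sampled on
intervals far shorter than the periods.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Ncal$ be a von Neumann algebra with a normal semifinite faithful trace
$\tau$, and let $\gamma$ be an automorphism of $\Ncal$ with
$\tau\circ\gamma=\tau$. The letter $p$ always denotes a prime, and $\pi(N)$ is
the number of primes up to $N$. This paper is about the averages
\[
  A_N(x):=\frac1{\pi(N)}\sum_{p\le N}\gamma^p(x),\qquad N\ge2.
\]
Hong and Wang \cite[Theorem~1.1]{HW} showed that, for $1<r<\infty$, they satisfy
a strong maximal inequality on $L_r(\Ncal)$ and converge bilaterally almost
uniformly (b.a.u.). This extends the theorem of Bourgain \cite{Bourgain} and
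Wierdl \cite{Wierdl}. Hong, Li, Ricard and Wang \cite{HLRW} have since obtained
the same range for polynomial averages. On $L_1(\Ncal)$, Cadilhac, Le Merdy and
Zadeh \cite{CLZ} proved convergence along certain sparse random sequences. For
the primes the $L_1$ statement is false, as LaVictoire \cite{LaV} showed by
extending the method of Buczolich and Mauldin \cite{BM}.

It is therefore natural to ask how much integrability the prime averages need.
In the commutative case, Trojan \cite{Trojan} proved convergence on
$L(\log L)^2\log\log L$. Lacey, Mousavi and Rahimi \cite{LMR} proved related
sparse bounds, and saved one logarithm under the generalized Riemann hypothesis;
see also Mousavi \cite{Mousavi} for prime squares. We know of no earlier result
below $L_r$, $r>1$, for noncommutative prime averages, and of no explicit Orlicz
class on which divergence was known.

We show that the answer lies below every iterated logarithm. Put $\log^*t=0$ for
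$0\le t\le1$ and $\log^*t=1+\log^*(\log t)$ for $t>1$, and set
\[
  \ell(t):=\log(\e+\log^*t),\qquad
  \Phi(t):=t\,\ell(t)\log\bigl(\e\,\ell(t)\bigr),\qquad
  \Phi_0(t):=t\,\ell(t).
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $x$ be a
$\tau$-measurable operator with $\tau(\Phi(|x|))<\infty$. For every $\lambda>0$
there is a projection $e\in\Ncal$ such that
\begin{equation}\label{eq:main}
  \sup_{N\ge2}\|eA_N(x)e\|_\infty\le\lambda,
  \qquad
  \tau(e^\perp)\le C\,\tau\bigl(\Phi(|x|/\lambda)\bigr).
\end{equation}
Moreover, $A_N(x)$ converges b.a.u.\ to an element of $L_1(\Ncal)$. If $\Ncal$ is
commutative, both assertions hold with $\Phi_0$ in place of $\Phi$.
\end{theorem}

The strong maximal inequality of \cite{HW} follows from \eqref{eq:main}; see
Remark~\ref{rem:strong}. Our second theorem shows that the function $\ell$ is
not an artifact of the proof.

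\begin{theorem}\label{thm:lower}
Let $\Theta\colon[0,\infty)\to[1,\infty)$ be nondecreasing, with
\[
  \Theta(t)=o\Bigl(\frac{\ell(t)}{\log(\e\,\ell(t))}\Bigr)
  \qquad\text{as }t\to\infty.
\]
There are an ergodic rotation of a compact abelian group and a function $f\ge0$
such that $\int f\,\Theta(f)<\infty$ and $\limsup_NA_N(f)=\infty$ almost
everywhere.
\end{theorem}

Write $L(\log\log^*L)^\alpha$ for the set of $x$ with
$\tau(|x|\,\ell(|x|)^\alpha)<\infty$. The two theorems determine the critical
exponent in this scale.

\begin{corollary}
The individual ergodic theorem along the primes holds on
$L(\log\log^*L)^\alpha$ if $\alpha>1$ and fails if $\alpha<1$. For commutative
systems it holds if and only if $\alpha\ge1$.
\end{corollary}

We do not decide the case $\alpha=1$ for noncommutative algebras. More precisely,
our upper and lower bounds differ by a factor $\log\ell$ in the commutative case
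and by $(\log\ell)^2$ in general.

The proof of \eqref{eq:main} has three parts. First, we majorize the primes by a
smooth Selberg sieve weight, in the form used by Green and Tao
\cite[Appendix~D]{GT}. We remove the effect of large sieving primes with the
$L_2$ method of Fefferman \cite{Fefferman}, which was adapted to sparse averages
in \cite{UZ,LaVrandom} and to operators in \cite{CLZ}. What remains is a sum of
martingales. Each acts on one range of heights of $x$ and has its own period.

The second part is the main new step. These martingales have no common filtration
on $\Z$, but they acquire one if the residue class is made an independent
variable. In that larger algebra we replace Cuculescu's projections by a
polynomial of controlled degree. We then prove that such a polynomial has almost
the same trace on $\Z$. For this we use Chebyshev polynomials, as in the
approximate inclusion--exclusion of Linial and Nisan \cite{LN}. The outcome is a
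weak type $(1,1)$ bound, with an absolute constant, on blocks of scales so long
that only $O(\log^*t)$ of them are relevant at height $t$.

Third, we add the blocks by a noncommutative variant of the lemma of Stein and
Weiss \cite{SW} on sums of weak type estimates. This gives the outer logarithm.

The construction behind Theorem~\ref{thm:lower} uses thickened sets of residues,
an idea taken from \cite{BM,LaV}. We arrange them in a short recursion in which
the height of the tower can be counted.

Section~\ref{sec:pre} sets up the notation. In Section~\ref{sec:max} we reduce
\eqref{eq:main} to a local model, which is treated in Section~\ref{sec:model}.
Section~\ref{sec:bau} deduces b.a.u.\ convergence, taking convergence on a dense
class from \cite{HW}. Theorem~\ref{thm:lower} is proved in
Section~\ref{sec:lower}, independently of Sections~\ref{sec:max}--\ref{sec:bau}.

\bigskip

{\bf Notation.}
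All constants $C$, and all constants implied by $\lesssim$, are absolute. The set
of primes is $\PP$, and $\mu$ and $\vphi$ are the functions of M\"obius and Euler.
Intervals are intervals of integers. The mean of a periodic function $g$ on $\Z$
is written $\E g$ or $\E_yg(y)$, and its average over an interval $I$ is
$\E_{y\in I}g(y)$.

\section{Preliminaries}\label{sec:pre}

\subsection{Weak maximal estimates and b.a.u.\ convergence}

We refer to \cite{FK} for $\tau$-measurable operators and the spaces $L_r$. A
sequence $x_n$ converges \emph{b.a.u.}\ to $x$ if for each $\varepsilon>0$ some
projection $e$ satisfies $\tau(e^\perp)<\varepsilon$ and
$\|e(x_n-x)e\|_\infty\to0$. This implies convergence in measure.

For a family $(x_i)$ of self-adjoint operators and $\lambda>0$, put
\[
  \dd_\lambda(x_i):=\inf\{\tau(e^\perp): e\text{ is a projection and }
  ex_ie\le\lambda e\text{ for all }i\}.
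\]
We write $(x_i)\prec\alpha$ if $\dd_C(x_i)\le C\alpha$ for an absolute constant
$C$. The quantity $\dd_\lambda$ is monotone in the $x_i$. Since
$\tau((\bigwedge e_k)^\perp)\le\sum\tau(e_k^\perp)$, it is subadditive under
unions of families, and
\begin{equation}\label{eq:d}
  \dd_{\lambda+\lambda'}(x_i+y_i)\le\dd_\lambda(x_i)+\dd_{\lambda'}(y_i),
  \qquad
  \dd_\lambda(x_i)\le\lambda^{-r}\sum_i\|x_i\|_r^r\quad(r=1,2).
\end{equation}

We use Cuculescu's inequality \cite{Cuculescu} in the following form. Let
$(E_j)$ be the trace-preserving conditional expectations onto a finite chain of
subalgebras of a finite von Neumann algebra, and let $x\ge0$. For each
$\lambda>0$, the largest of these subalgebras contains a projection $e$ with
\begin{equation}\label{eq:cuculescu}
  eE_j(x)e\le\lambda e\quad\text{for all }j,
  \qquad \tau(e^\perp)\le\tau(x)/\lambda.
\end{equation}

\subsection{Number-theoretic estimates and parameters}

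We use the estimates of Chebyshev and Mertens freely. The Siegel--Walfisz theorem
is needed only in Section~\ref{sec:lower}. All of these are in \cite{MV}. For
$m\ge1$ put
\[
  w_m:=2^{2^m},\qquad j_m:=w_m^2=w_{m+1},\qquad W_m:=\prod_{p\le w_m}p.
\]
Let $\chi_m$ be the indicator function of the integers coprime to $W_m$, and let
$\nu_m:=\frac{W_m}{\vphi(W_m)}\chi_m$. Then
\begin{equation}\label{eq:nu}
  W_m\le4^{w_m}\le2^{j_m},\qquad \E\nu_m=1,\qquad
  \nu_m\lesssim2^m,\qquad \nu_{m+1}\lesssim\nu_m.
\end{equation}
Fix a sufficiently large absolute integer $m_0$, and define
\[
  a_1:=m_0,\qquad a_{t+1}:=\lfloor2^{a_t/4}\rfloor.
\]
The interval $[a_t,a_{t+1})$ is the $t$-th \emph{block}. Since
$a_{t+2}\ge\e^{a_t}$, we have
\begin{equation}\label{eq:tower}
  \log^*a_t\ge t/2.
\end{equation}
For $j>j_{m_0}$, let $m(j)$ be the integer $m$ with $j_m<j\le j_{m+1}$.

\subsection{Dyadic averages and their lifts}\label{subsec:lifts}

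Let $\Mcal$ be a von Neumann algebra with a finite normal faithful trace, not
necessarily normalized. Let $\bar m$ be one of the numbers $a_t$, as large as we
wish; no estimate will depend on it. Put
\[
  \I:=[0,2^{j_{\bar m}}),\qquad
  \Acal:=\ell_\infty(\I)\otimes\Mcal,\qquad
  \Bcal:=\ell_\infty(\I\times\Z/W_{\bar m}\Z)\otimes\Mcal.
\]
The traces on $\Acal$ and $\Bcal$ are $\sum_n\tau(f(n))$ and
$\sum_n\E_y\tau(F(n,y))$. Both are denoted by $\tau$, and we identify $\Acal$
with the elements of $\Bcal$ that do not depend on $y$. Scales $j$ are always at
most $j_{\bar m}$.

Let $I_j(n)$ be the dyadic interval of length $2^j$ containing $n$, and let $E_j$
be the operator that averages the variable $n$ over $I_j(n)$. For $f\in\Acal$ and
$\nu\colon\Z\to\R$, define
\[
  T_j[\nu]f(n):=2^{-j}\sum_{h\in I_j(n)}\nu(n-h)f(h),
  \qquad
  S_j[\nu]f(n,y):=2^{-j}\sum_{h\in I_j(n)}\nu(y-h)f(h).
\]
The second operator is used only for $W_{\bar m}$-periodic $\nu$. The map
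\[
  \iota\colon\Bcal\to\Acal,\qquad \iota F(n):=F(n,n),
\]
is a unital $*$-homomorphism. We have $\iota S_j[\nu]f=T_j[\nu]f$ and
$\tau(S_j[\nu_m]f)=\tau(f)$, and $E_jS_{j'}[\nu]f=S_j[\nu]f$ for $j\ge j'$. Thus
the lifted averages are martingales. However, $\iota$ does not preserve the
trace.

Let $\Bcal_{j,m}$ be the algebra of elements that depend only on $I_j(n)$ and on
$y\bmod W_m$. If $j\ge j_m$, then by \eqref{eq:nu} each class modulo $W_m$ meets
$I_j(n)$ in at most $2^{j+1}/W_m$ points. Hence
\begin{equation}\label{eq:easy-sampling}
  \tau(\iota F)\le2\tau(F),\qquad 0\le F\in\Bcal_{j,m},\quad j\ge j_m.
\end{equation}

\begin{lemma}\label{lem:doob}
Let $j'\ge j_m$, and let $F\in\Bcal_{j',m}$ be self-adjoint. For every
$\lambda>0$,
\[
  \dd_\lambda\bigl((\iota E_jF)_{j\ge j'}\bigr)\le2\lambda^{-1}\|F\|_1,
  \qquad
  \dd_{2\lambda}\bigl((\iota E_jF)_{j\ge j'}\bigr)\le2\lambda^{-2}\|F\|_2^2.
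\]
\end{lemma}

\begin{proof}
We have $F\le|F|$ and $F\le\lambda+F^2/\lambda$. Apply \eqref{eq:cuculescu} in
$\Bcal_{j',m}$ to $|F|$ and to $F^2/\lambda$, and apply \eqref{eq:easy-sampling}
to $e^\perp$.
\end{proof}

\section{Maximal inequality for the prime averages}\label{sec:max}

The maximal assertion of Theorem~\ref{thm:main} comes from the following dyadic
estimate.

\begin{proposition}\label{prop:dyadic}
For every $f\in\Acal_+$,
\[
  \bigl(T_j[j\1_\PP]f\bigr)_{j\ge3}\prec\tau(\Phi(f)).
\]
If $\Mcal$ is commutative, $\Phi$ can be replaced by $\Phi_0$.
\end{proposition}

We begin with the transference, which follows \cite{HLW}.

\begin{proof}[Proof of the maximal assertion in Theorem~\ref{thm:main}]
The argument is the same for $\Phi$ and $\Phi_0$. Since
$\log^*(2t)\le1+\log^*t$, we have $\Phi(2t)\lesssim\Phi(t)$. The distribution
functions of $|\Re x|$ and $|\Im x|$ are at most twice that of $|x|$. By scaling
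and by splitting $x$ into four positive parts, it suffices to prove
$(A_N(x))_N\prec\tau(\Phi(x))$ for $x\ge0$.

Suppose first that $x$ is bounded and that its support has finite trace. Fix
$N_0\ge2$ and put $f(n):=\gamma^{-n}(x)\1_{[1,2N_0]}(n)$. This function takes
values in a corner $\Mcal$ of $\Ncal$ of finite trace. Let
$n_0:=\sum_{i=0}^{N_0+3}4^i$ and $f':=f(\cdot-n_0)$, and take $\I$ large enough to
contain both supports.

Let $N_0<n\le2N_0$ and $2\le N\le N_0$, and choose $j$ with
$2^{j-3}<N\le2^{j-2}$. The distance from $n_0$ to $2^j\Z$ is at least $2^{j-2}$.
So one of the intervals $[n-N,n]$ and $n_0+[n-N,n]$ lies in a dyadic interval of
length $2^j$. As $\pi(N)\gtrsim2^j/j$,
\[
  \gamma^{-n}(A_N(x))=\frac1{\pi(N)}\sum_{p\le N}f(n-p)
  \lesssim T_j[j\1_\PP]f(n)+T_j[j\1_\PP]f'(n+n_0).
\]
Apply Proposition~\ref{prop:dyadic} to $f$ and $f'$, and add $1_\Ncal-1_\Mcal$ to
the resulting projections. We obtain projections $e(n)\in\Ncal$ with
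$\sum_n\tau(e(n)^\perp)\lesssim N_0\tau(\Phi(x))$ and
$e(n)\gamma^{-n}(A_N(x))e(n)\le C$. For a suitable $n\in(N_0,2N_0]$, the
projection $e=\gamma^n(e(n))$ then satisfies $\tau(e^\perp)\lesssim\tau(\Phi(x))$
and $eA_N(x)e\le C$ for all $N\le N_0$.

For general $x\ge0$, apply this to $x_i:=x\1_{[1/i,i]}(x)$ with $N_0=i$, and call
the projection $e_i$. Since $(x_i)$ increases,
$\|A_N(x_k)^{1/2}e_i\|_\infty\le C$ for $N,k\le i$. A weak$^*$ cluster point $h$
of $(e_i)$ satisfies $0\le h\le1$, $\tau(1-h)\lesssim\tau(\Phi(x))$, and
$\|A_N(x_k)^{1/2}h\|_\infty\le C$ for all $N$ and $k$. Put $e:=\1_{[1/2,1]}(h)$.
Then $\tau(e^\perp)\le2\tau(1-h)$ and $eA_N(x_k)e\le4C^2$. Since $x_k\to x$ in
$L_1$, the same bound holds for $eA_N(x)e$.
\end{proof}

We shall reduce Proposition~\ref{prop:dyadic} to the following statement, in
which each piece of $f$ is averaged against one fixed periodic weight. It is
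proved in Section~\ref{sec:model}.

\begin{proposition}\label{prop:model}
Let $f_k\in\Acal_+$ for $m_0\le k<\bar m$, and put
$\alpha_t:=\sum_{a_t\le k<a_{t+1}}\|f_k\|_1$. Then
\[
  \Bigl(\sum_{k=m_0}^{m(j)}T_j[\nu_k]f_k\Bigr)_{j>j_{m_0}}
  \prec\sum_t\alpha_t\log(\e+t)\log\bigl(\e\log(\e+t)\bigr).
\]
If $\Mcal$ is commutative, the last logarithmic factor can be omitted.
\end{proposition}

\subsection{A sieve majorant}

\begin{lemma}\label{lem:sieve}
Let $j>j_{m_0}$ and $m=m(j)$. There are functions $\rho_j\colon\Z\to[0,\infty)$
and $\kappa_j\colon\Z\to\R$ such that
\begin{equation}\label{eq:sieve}
  j\1_\PP\le C\nu_m+\rho_j+\kappa_j.
\end{equation}
Moreover, for every interval $I$ of length $2^j$ and every integer $d$ with
$|d|<2^j$,
\begin{equation}\label{eq:sieve-bounds}
  \E_{n\in I}\rho_j(n)\lesssim j^{-3/2},
  \qquad
  |\E_{n\in I}\kappa_j(n)\kappa_j(n+d)|\lesssim j\1_{d=0}+j^{-6}.
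\end{equation}
\end{lemma}

\begin{proof}
Put $R:=2^{j/8}$, $w:=w_{m+5}$ and $W:=W_{m+5}$. Then $j^8\le w\le j^{16}\le R$.
Fix a smooth function $\zeta\colon\R\to[0,1]$ supported in $[-1,1]$ with
$\zeta(0)=1$, and let
\[
  \Gamma(n):=\sum_{d\mid n}\mu(d)\,\zeta\Bigl(\frac{\log d}{\log R}\Bigr),
  \qquad \beta:=j\Gamma^2.
\]
These functions are periodic, and $\beta(p)=j$ for $p>R$.

Write $\zeta(u)=\int\widehat\zeta(\xi)\e^{-i\xi u}\,d\xi$, where $\widehat\zeta$
decays rapidly. For $k\in\{2,4\}$,
\[
  \Gamma(n)^k=\int_{\R^k}\prod_{p\le R,\ p\mid n}b_p(\xi)\,
  \prod_{l=1}^k\widehat\zeta(\xi_l)\,d\xi,
  \qquad
  b_p(\xi):=\prod_{l=1}^k\bigl(1-p^{-i\xi_l/\log R}\bigr).
\]
Here $|b_p|\le\min(2,|\xi|\log p/\log R)^k$. Splitting the primes at
$R^{1/(2+|\xi|)}$ and using Mertens' estimates, we get
$\sum_{p\le R}|b_p|/p\lesssim\log(2+|\xi|)$. Therefore
\[
  \prod_{p\le R}\Bigl(1-\frac1p+\frac{|b_p|}p\Bigr)\lesssim\frac{(2+|\xi|)^C}{j},
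\]
and each factor on the left is at least $1/2$. The events $p\mid n$ are
independent, so integration in $\xi$ gives
\begin{equation}\label{eq:beta}
  \E\beta\lesssim1,\qquad \E\beta^2\lesssim j,\qquad
  \E(\beta\1_{p\Z})\lesssim\frac{(\log p)^2}{pj^2}\quad(p\le R),\qquad
  |\beta_q|\lesssim\prod_{p\mid q}\frac{10}p.
\end{equation}
Here $\beta_q$ is the Fourier coefficient of $\beta$ at a reduced fraction $a/q$.
It does not depend on $a$, and it vanishes unless $q$ is squarefree. For the last
bound we used that the nontrivial Fourier coefficients of $1+(b_p-1)\1_{p\Z}$
modulo $p$ equal $(b_p-1)/p$.

Let $\beta'\ge0$ be the conditional expectation of $\beta$ given $n\bmod W$. This
operation sends $\1_{d\Z}$ to $\frac{(d,W)}d\1_{(d,W)\Z}$. Hence $\beta'$ is
constant on the integers coprime to $W$, and \eqref{eq:beta} shows that
$\beta'\lesssim\nu_{m+5}\lesssim\nu_m$ there. Thus \eqref{eq:sieve} holds with
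\[
  \kappa_j:=\beta-\beta',\qquad
  \rho_j:=\beta'\sum_{p\le w}\1_{p\Z}+j\1_{[1,R]}.
\]

Both $\beta$ and $\beta'$ are linear combinations of functions $\1_{d\Z}$, and
the absolute values of the coefficients sum to at most $jR^2$. The proportion of
$I$ occupied by a residue class differs from its density by at most $2^{-j}$. So
in \eqref{eq:sieve-bounds} we may drop the term $j\1_{[1,R]}$ and replace
$\E_{n\in I}$ by $\E$, at a cost of $O(2^{-j/4})$.

By \eqref{eq:beta},
$\sum_{p\le w}\E(\beta'\1_{p\Z})=\sum_{p\le w}\E(\beta\1_{p\Z})\lesssim(\log w)^2/j^2$.
This gives the first bound. Also $\E\kappa_j^2\le\E\beta^2\lesssim j$. Finally,
let $0<|d|<2^j$ and put $c_p:=100(p,d)/p^2$. The Ramanujan sum of modulus $q$ at
$d$ has absolute value at most $(q,d)$. Parseval's identity therefore gives
\[
  |\E_n\kappa_j(n)\kappa_j(n+d)|
  \le\sum_{q\nmid W}|\beta_q|^2(q,d)
  \lesssim\Bigl(\sum_{p>w}c_p\Bigr)\prod_p(1+c_p)
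  \lesssim\frac jw(\log j)^{100}\lesssim j^{-6}.
\]
We used that $d$ has at most $j$ prime factors, so that
$\sum_{p\mid d}1/p\le\log\log j+C$.
\end{proof}

\subsection{Removing primes that are large compared with the height}

\begin{lemma}\label{lem:large-primes}
Let $m_0\le l<\bar m$ and $s:=w_{l-1}$. If $g\in\Acal$ and $0\le g\le2^s$, then
\[
  \dd_{3\cdot2^{-l}}\bigl((T_j[\nu_{l+1}-\nu_l]g)_{j\ge j_{l+1}}\bigr)
  \lesssim2^{-l}\|g\|_1.
\]
\end{lemma}

\begin{proof}
Put $j:=j_{l+1}$, $\nu:=\nu_{l+1}-\nu_l$ and $D:=S_j[\nu]g\in\Bcal_{j,l+1}$. In
this proof $p$ runs over the primes in $(w_l,w_{l+1}]$, and $\omega(d)$ counts
those that divide $d$. Note that $\sum1/p\lesssim1$ and $w_l=s^2$. By the Chinese
remainder theorem and \eqref{eq:nu},
\[
  c(d):=\E_y\nu(y)\nu(y+d)
  \le C2^l\Bigl(\prod_{p\mid d}\frac p{p-1}-1\Bigr)
  \le C2^l\min\Bigl(1,\frac{\omega(d)}{s^2}\Bigr).
\]
We have $\sum_{0<d<2^j}2^{\omega(d)}\le2^j\prod_p(1+1/p)\lesssim2^j$. Hence
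$\omega(d)\le2s$ for all but $O(2^{j-2s})$ of the integers $|d|<2^j$. Let
$F:=E_jg$ and $c_+:=\max(c,0)$. Using $g\le2^s$ for the exceptional differences,
we obtain
\begin{equation}\label{eq:covariance}
  2^{-j}\sum_{h'\in I_j(h)}c_+(h-h')g(h')\le\varepsilon\,(1+F(h)),
  \qquad \varepsilon:=C2^l/s.
\end{equation}

Put $A:=(1+F)^{1/4}$ and $\widetilde D:=A^{-1}DA^{-1}$. The operator $A$ is
constant on each $I_j(h)$. The traces in the next sum are nonnegative, so
\eqref{eq:covariance} gives
\[
  \|\widetilde D\|_2^2
  =\sum_h2^{-j}\sum_{h'\in I_j(h)}c(h-h')\,
  \tau\bigl(A(h)^{-2}g(h)A(h)^{-2}g(h')\bigr)
  \le\varepsilon\|g\|_1.
\]
Let $q:=\1_{[0,1]}(F)$. Then $\|qA\|_\infty\le2^{1/4}$ and
$\|q^\perp A\|_2^2\le\|q^\perp A\|_4^4\le2\|g\|_1$. H\"older's inequality,
applied to the four corners of $D=A\widetilde DA$, yields
\[
  \|qDq\|_2^2\lesssim\varepsilon\|g\|_1,
  \qquad
  \|D-qDq\|_1\lesssim\varepsilon^{1/2}\|g\|_1.
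\]
Apply Lemma~\ref{lem:doob} to these two pieces with $\lambda=2^{-l}$. Since
$s=2^{2^{l-1}}$, we have $4^l\varepsilon+2^l\varepsilon^{1/2}\lesssim2^{-l}$.
\end{proof}

\subsection{Reduction to the local model}

\begin{proof}[Proof of Proposition~\ref{prop:dyadic}, assuming
Proposition~\ref{prop:model}]
Let $H_j:=2^j/j$, so that $H_{j+1}\ge\frac32H_j$ for $j\ge3$. The operators
$T_j[j\1_\PP]$ are uniformly bounded on $\Acal$. We may therefore assume that
$f\1_{[0,H_j]}(f)=0$ for $j=j_{m_0}$. Put
\[
  f^{(j)}:=f\1_{[0,H_j]}(f),\qquad
  f_k:=f^{(j_{k+1})}-f^{(j_k)},\qquad
  f_{\le m}:=\sum_{k=m_0}^mf_k.
\]

\medskip\noindent\emph{Step 1.}
The support of $T_j[j\1_\PP](f-f^{(j)})$ has trace at most
$\pi(2^j)\,\tau(\1_{(H_j,\infty)}(f))$. Since $\pi(2^j)\lesssim H_j$ and
$\sum_{H_j<t}H_j\lesssim t$, these traces sum to $O(\|f\|_1)$. So we may replace
$f$ by $f^{(j)}$ at scale $j$. Only the scales $j>j_{m_0}$ remain, and for them
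we use \eqref{eq:sieve}.

\medskip\noindent\emph{Step 2.}
By \eqref{eq:sieve-bounds}, $\|T_j[\rho_j]f^{(j)}\|_1\lesssim j^{-3/2}\|f\|_1$.
Hence $(T_j[\rho_j]f^{(j)})_j\prec\|f\|_1$.

For $\kappa_j$, let $q_j:=\1_{[0,j^2]}(E_jf)$ and $g_j:=q_jf^{(j)}q_j$. Then
$\sum_j\tau(q_j^\perp)\lesssim\|f\|_1$ and
$q_j(T_j[\kappa_j]f^{(j)})q_j=T_j[\kappa_j]g_j$. Expand the square, and use
\eqref{eq:sieve-bounds} together with $\tau(g_j(h)g_j(h'))\ge0$. This gives
\[
  \|T_j[\kappa_j]g_j\|_2^2
  \lesssim j2^{-j}\|g_j\|_2^2+j^{-6}\|E_jg_j\|_2^2
  \le H_j^{-1}\|f^{(j)}\|_2^2+j^{-4}\|f\|_1.
\]
Because $\sum_{H_j\ge t}H_j^{-1}\lesssim1/t$, the right side sums to
$O(\|f\|_1)$. By \eqref{eq:d}, $(T_j[\kappa_j]f^{(j)})_j\prec\|f\|_1$.

\medskip\noindent\emph{Step 3.}
Let $m=m(j)$. Then $f^{(j)}\le f_{\le m}$, and
\[
  T_j[\nu_m]f_{\le m}
  =\sum_{k=m_0}^mT_j[\nu_{\min(m,k+3)}]f_k
  +\sum_{m_0+3\le l<m}T_j[\nu_{l+1}-\nu_l]f_{\le l-3}.
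\]
In the second sum, $j>j_{l+1}$ and $f_{\le l-3}\le2^{j_{l-2}}=2^{w_{l-1}}$. By
Lemma~\ref{lem:large-primes} and \eqref{eq:d}, these sums form a family that is
$\prec\|f\|_1$. By \eqref{eq:nu}, the first sum is at most
$C\sum_{k=m_0}^mT_j[\nu_k]f_k$, and Proposition~\ref{prop:model} applies.

If $k$ lies in the $t$-th block, every nonzero spectral value $u$ of $f_k$
satisfies $u\ge H_{j_k}\ge a_t$. Then $\log(\e+t)\lesssim\ell(u)$ by
\eqref{eq:tower}. The bound in Proposition~\ref{prop:model} is thus
$O(\tau(\Phi(f)))$, and it is $O(\tau(\Phi_0(f)))$ in the commutative case. Since
$\|f\|_1\le\tau(\Phi_0(f))\le\tau(\Phi(f))$, the proof is complete.
\end{proof}

\section{Maximal inequality for the local model}\label{sec:model}

We now prove Proposition~\ref{prop:model}. The central fact is that there is no
loss inside a single block.

\begin{proposition}\label{prop:block}
Let $[a,K)$ be a block with $K\le\bar m$. Let $f_k\in\Acal_+$ for $a\le k<K$, and
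put $f:=\sum_kf_k$. Then
\[
  \Bigl(\sum_{k=a}^{m(j)}T_j[\nu_k]f_k\Bigr)_{j_a<j\le j_K}\prec\|f\|_1.
\]
\end{proposition}

Its proof is given in Subsection~\ref{subsec:block}. We first explain how the
blocks are added.

\subsection{From one block to all blocks}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Put $M_j^t:=\sum_{a_t\le k<a_{t+1}}T_j[\nu_k]f_k$. If $m(j)$ lies in the block
numbered $u=u(j)$, then
\[
  \sum_{k=m_0}^{m(j)}T_j[\nu_k]f_k
  =\sum_{k=a_u}^{m(j)}T_j[\nu_k]f_k+\sum_{1\le t<u}M_j^t.
\]
By Proposition~\ref{prop:block} and a union over $u$, the first terms on the
right form a family that is $\prec\sum_u\alpha_u$.

For $n\ge1$, call the intervals $[i\,n!,(i+1)n!)$ with $i\ge1$ the \emph{cells}
of generation $n$. Each interval $[1,u)$ is a disjoint union of cells, with at
most $2n$ cells of generation $n$. Indeed, suppose that $R!\le u<(R+1)!$. For
$n<R$, the interval $[n!,(n+1)!)$ consists of $n$ cells of generation $n$. The
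expansion $u=\sum_{n\le R}u_nn!$ with $0\le u_n\le n$ splits $[R!,u)$ into at
most $n$ cells of each generation $n$.

Let $Q=[t',t'')$ be a cell of generation $n$ with $a_{t''}\le\bar m$. Put
$\alpha_Q:=\sum_{t\in Q}\alpha_t$, and put $M_j^Q:=\sum_{t\in Q}M_j^t$ for
$j\ge j_{a_{t''}}$. This range contains every $j$ with $Q\subset[1,u(j))$.
Lemma~\ref{lem:doob} gives $\dd_\lambda(M_j^Q)\le2\alpha_Q/\lambda$ for all
$\lambda>0$. Let $h:=\lceil3\log_2(n+1)\rceil$. Taking successive infima of
projections, we find $e_0\ge e_1\ge\dots\ge e_h$ with
\[
  e_iM_j^Qe_i\le2^{-i}e_i,\qquad \tau(e_i^\perp)\lesssim2^i\alpha_Q.
\]
Write $e_Q:=e_0=e_h+\sum_{i<h}q_i$, where $q_i:=e_i-e_{i+1}$. Since $M_j^Q\ge0$,
the Cauchy--Schwarz inequality gives
\[
  e_QM_j^Qe_Q\le2e_hM_j^Qe_h+2h\sum_{i<h}q_iM_j^Qq_i\le2n^{-3}+z_Q,
  \qquad z_Q:=2h\sum_{i<h}2^{-i}q_i.
\]
The operator $z_Q$ does not depend on $j$, and $\tau(z_Q)\lesssim h^2\alpha_Q$. If
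$\Mcal$ is commutative, there are no cross terms. We then omit the factor $2h$ in
$z_Q$ and get $\tau(z_Q)\lesssim h\alpha_Q$.

Let $e:=\1_{[0,1]}(\sum_Qz_Q)\wedge\bigwedge_Qe_Q$. For every $j$,
\[
  e\Bigl(\sum_{t<u(j)}M_j^t\Bigr)e\le\Bigl(1+\sum_{n\ge1}4n^{-2}\Bigr)e.
\]
An index $t$ lies in one cell of generation $n$ if $n!\le t$, and in none
otherwise. Hence
\[
  \tau(e^\perp)\lesssim\sum_t\alpha_t\sum_{n!\le t}\log^2(n+1),
\]
with $\log(n+1)$ in place of its square in the commutative case. To finish, note
that $R!\le t$ implies both $R\lesssim\log(\e+t)$ and
$\sum_{n\le R}\log(n+1)\lesssim\log(\e+t)$.
\end{proof}

\subsection{A sampling lemma for noncommutative words}

Inside a block, the larger periods $W_k$ far exceed the length $2^{j_a}$, so
\eqref{eq:easy-sampling} is not enough. The next lemma replaces it for
polynomial expressions.

Fix $K$. A \emph{letter of mass at most $\alpha$} is a function
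$Y\colon\Z\to\Mcal$ given by a finite sum
\[
  Y(y)=\sum_i\chi_{k_i}(y-h_i)\,x_i,
\]
where $k_i\le K$, $h_i\in\Z$, $x_i\in\Mcal_+$, $\sum_ix_i\le1$ and
$\sum_i\tau(x_i)\le\alpha$.

\begin{lemma}\label{lem:sampling}
Let $r\ge2^K$ be an integer larger than an absolute constant, and let $I$ be an
interval of length at least $2^{r^7}$. If $1\le u\le r$ and $Y_1,\dots,Y_u$ are
letters of mass at most $\alpha$, then
\[
  \bigl|\E_{y\in I}\tau(Y_1(y)\cdots Y_u(y))-\E_y\tau(Y_1(y)\cdots Y_u(y))\bigr|
  \le4^{-r}\alpha.
\]
\end{lemma}

\begin{proof}
Let $\E'$ stand for either of the two averages. Put $w:=w_K\le2^r$, $s:=r^4$ and
$M:=36sr$. With $\mathsf T_s$ the Chebyshev polynomial of degree $s$, set
\[
  P(t):=\frac{\mathsf T_s(1+2(1-t)/M)}{\mathsf T_s(1+2/M)}.
\]
Recall that $|\mathsf T_s(z)|\le1$ for $|z|\le1$, that
$|\mathsf T_s(z)|\le(2|z|)^s$ for $|z|\ge1$, and that
$\mathsf T_s(1+2/M)\ge\frac12(1+2/\sqrt M)^s\ge\frac12\e^{s/\sqrt M}$. It follows
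that $P(0)=1$, that $|P|\le1$ on $\{0,\dots,s\}$, and that
\[
  |P(t)-\1_{t=0}|\le2\exp(-r^{3/2}/6)+(4t/M)^s,\qquad t=0,1,2,\dots.
\]

Let $\omega_k(y)$ be the number of primes $p\le w_k$ dividing $y$, so that
$\chi_k=\1_{\omega_k=0}$. Expand $\omega_k^{sr}$ as a sum over $sr$-tuples of
primes. In a tuple, each prime either repeats an earlier one or multiplies the
density by $1/p$. Hence, for $k\le K$ and all $h$,
\[
  \E'\omega_k(y-h)^{sr}
  \le\Bigl(sr+\sum_{p\le w}\frac1p\Bigr)^{sr}+\frac{w^{sr}}{|I|}\le(3sr)^{sr}.
\]
For large $r$ we conclude that
\begin{equation}\label{eq:approx}
  \bigl(\E'|P(\omega_k(y-h))-\chi_k(y-h)|^r\bigr)^{1/r}
  \le2\exp(-r^{3/2}/6)+3^{-s}\le8^{-r}.
\end{equation}

Let $\widetilde Y$ be obtained from a letter $Y$ by replacing each $\chi_{k_i}$
with $P(\omega_{k_i})$. For scalars $c_i$,
\[
  \Bigl\|\sum_ic_ix_i\Bigr\|_u\le\Bigl(\sum_i|c_i|^u\tau(x_i)\Bigr)^{1/u},
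\]
by interpolation between $u=1$ and $u=\infty$. Thus, in the space
$L_u(\E'\otimes\tau)$, we have $\|Y\|_u\le\alpha^{1/u}$, and \eqref{eq:approx}
gives $\|Y-\widetilde Y\|_u\le8^{-r}\alpha^{1/u}$. By H\"older's inequality,
\begin{equation}\label{eq:word-error}
  \bigl|\E'\tau(Y_1\cdots Y_u)-\E'\tau(\widetilde Y_1\cdots\widetilde Y_u)\bigr|
  \le\bigl((1+8^{-r})^u-1\bigr)\alpha\le2r8^{-r}\alpha.
\end{equation}

Newton's formula gives $P(t)=\sum_{l\le s}c_l\binom tl$ with $|c_l|\le2^s$. Also,
$\binom{\omega_k}l$ is the sum of $\1_{d\Z}$ over the divisors $d$ of $W_k$ that
have $l$ prime factors. So $\widetilde Y=\sum_{d\le w^s}c_d'Y^d$, where
$|c_d'|\le2^s$, the function $Y^d$ is $d$-periodic, and $0\le Y^d\le\sum_ix_i$.

Consequently, $\tau(\widetilde Y_1\cdots\widetilde Y_u)$ is a linear combination
of functions that are bounded by $\alpha$ and have period at most $w^{sr}$. The
absolute values of the coefficients sum to at most $(2w)^{sr}$. Its two averages
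therefore differ by at most
\[
  2(2w^2)^{sr}|I|^{-1}\alpha\le2^{1+3r^6-r^7}\alpha.
\]
Together with \eqref{eq:word-error} for both choices of $\E'$, this proves the
lemma.
\end{proof}

\subsection{The weak type inequality on one block}\label{subsec:block}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
For $a\le m<K$ define
\[
  X_{j,m}:=\sum_{k=a}^mS_j[\nu_k]f_k\in\Bcal_{j,m},
  \qquad U_m:=X_{j_{m+1},m},\qquad U_{a-1}:=0.
\]
We must control $\iota X_{j,m}$ for $j_m\le j\le j_{m+1}$. Observe that
\begin{equation}\label{eq:super}
  0\le U_{m-1}\le X_{j_m,m},\qquad E_{j_{m+1}}X_{j_m,m}=U_m,
  \qquad\tau(U_m)\le\|f\|_1.
\end{equation}
We use the function $\psi(t):=\sqrt{1+t}-1$. It is operator monotone and operator
concave, and $0\le\psi(t)\le t/2$ for $t\ge0$.

\medskip\noindent\emph{Step 1: reduction to the operators $U_m$.}
Fix $m$, and put
\[
  A:=(1+U_m)^{1/2},\qquad B:=(1+X_{j_m,m})^{1/2},\qquad Z:=A^{-1}(B-A)^2A^{-1}.
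\]
By \eqref{eq:super}, $\tau(A^{-1}B^2)=\tau(A)$. Since $A\ge1$,
\[
  \tau(Z)\le\tau\bigl(A^{-1}(B-A)^2\bigr)=2\tau(A-B)
  \le2\tau(\psi(U_m))-2\tau(\psi(U_{m-1})).
\]
Applying $E_j$ to the inequality $B^2\le2A^2+2AZA$ gives
\[
  X_{j,m}\le2A^2+2AE_j(Z)A,\qquad j_m\le j\le j_{m+1}.
\]
By \eqref{eq:cuculescu}, there is a projection $e'\in\Bcal_{j_m,m}$ with
$e'E_j(Z)e'\le1$ for these $j$ and $\tau(1-e')\le\tau(Z)$. Let
$e_m\in\Bcal_{j_m,m}$ be the projection onto the kernel of $(1-e')A$. Then
$\tau(e_m^\perp)\le\tau(1-e')$ and $Ae_m=e'Ae_m$. Using \eqref{eq:easy-sampling}
and telescoping in $m$, we obtain
\begin{equation}\label{eq:oscillation}
  e_mX_{j,m}e_m\le4e_m(1+U_m)e_m\quad(j_m\le j\le j_{m+1}),
  \qquad \sum_m\tau(\iota e_m^\perp)\le2\|f\|_1.
\end{equation}

\medskip\noindent\emph{Step 2: a polynomial substitute for Cuculescu's
projections.}
Put
\[
  q_m:=\1_{[0,K^2]}(E_{j_{m+1}}f),\qquad Y_m:=q_mU_mq_m,\qquad L:=4^K.
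\]
Then $\tau(q_m^\perp)\le K^{-2}\|f\|_1$. By \eqref{eq:nu},
$K^2\|\nu_k\|_\infty\le L$ for $k\le K$, so $0\le Y_m\le L$. Consider the
polynomial
\[
  \theta(t):=\bigl(1-(t/L)^K\bigr)^{L^K}.
\]
On $[0,L]$ it satisfies $\max(0,1-t^K)\le\theta(t)\le\exp(-t^K)$. Hence, on that
interval,
\begin{equation}\label{eq:theta}
  t\,\theta(t)^2\le1,\qquad
  1-\theta(t)^2\le5\bigl(\psi(t)-\psi(t\,\theta(t)^2)\bigr)+t/K.
\end{equation}
For the second inequality, use $1-\theta^2\le2t^K\le t/K$ when $t\le1/2$. When
$t\ge1/2$, use the concavity of $\psi$ and $t\psi'(t)\ge1/5$.

Starting from $v_K:=1$, define for $m=K-1,\dots,a$
\[
  G_m:=v_{m+1}^*Y_mv_{m+1},\qquad v_m:=v_{m+1}\theta(G_m),
\]
and put $v:=v_a$. Each $v_m$ is a contraction fixed by $E_{j_{m+1}}$, and
$v_m^*Y_mv_m=G_m\theta(G_m)^2\le1$. Since $v$ is $v_m$ multiplied on the right by
a contraction,
\begin{equation}\label{eq:certificate}
  v^*Y_mv\le1,\qquad a\le m<K.
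\end{equation}
Moreover, $1-vv^*=\sum_mv_{m+1}(1-\theta(G_m)^2)v_{m+1}^*$. So \eqref{eq:theta}
gives
\begin{equation}\label{eq:defect}
  \tau(1-vv^*)\le
  5\sum_m\bigl[\tau(\psi(G_m))-\tau(\psi(v_m^*Y_mv_m))\bigr]+\|f\|_1.
\end{equation}

We show that this sum almost telescopes. By \eqref{eq:super},
$E_{j_{m+1}}(v_m^*U_{m-1}v_m)\le v_m^*U_mv_m$. Concavity and monotonicity of
$\psi$ then give, for $a<m<K$,
\[
  \tau(\psi(v_m^*U_{m-1}v_m))\le\tau(\psi(v_m^*U_mv_m)).
\]
The map $\xi\mapsto\tau(\psi(\xi^*\xi))$ is $1$-Lipschitz for the $L_1$ norm,
because $\tau((1+\xi^*\xi)^{1/2})$ is the trace norm of the column with entries
$1$ and $\xi$. Also, for every $l$,
\[
  \|U_l^{1/2}q_l^\perp v_m\|_1\le\tau(U_l)^{1/2}\tau(q_l^\perp)^{1/2}\le\|f\|_1/K.
\]
We may thus replace $U_l$ by $Y_l$ on both sides, and we get
\[
  \tau(\psi(G_{m-1}))\le\tau(\psi(v_m^*Y_mv_m))+2\|f\|_1/K.
\]
The sum in \eqref{eq:defect} is therefore at most
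$\tau(\psi(G_{K-1}))+2\|f\|_1\le3\|f\|_1$. Hence
\begin{equation}\label{eq:lifted-trace}
  \tau(1-vv^*)\le16\|f\|_1.
\end{equation}

\medskip\noindent\emph{Step 3: return to the integers.}
Each $v_m$ is a noncommutative polynomial in the operators $Y_l/L$, with constant
term $1$. Say that a polynomial has \emph{size at most $n$} if its degree is at
most $n$ and the absolute values of its coefficients sum to at most $2^n$. Let
$\delta:=KL^K$. If $v_{m+1}$ has size at most $n$, then $v_m$ has size at most
$n':=n+\delta(2n+1)$, and $2n'+1=(2\delta+1)(2n+1)$. It follows that $1-vv^*$ has
no constant term and has size at most
\[
  (2\delta+1)^K\le2^{3K^3}=:r.
\]
Since $K\le2^{a/4}$ and $a\ge m_0$, we have $r^7\le2^{2^{a+1}}=j_a$.

Let $I$ be a dyadic interval of length $2^{j_a}$. For $n\in I$, the function
$y\mapsto Y_m(n,y)/L$ does not depend on $n$. It is a letter with coefficients
\[
  L^{-1}\|\nu_k\|_\infty2^{-j_{m+1}}q_m(n)f_k(h)q_m(n),
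  \qquad a\le k\le m,\quad h\in I_{j_{m+1}}(n).
\]
Its mass is at most $\alpha_I:=\sum_{a\le l<K}\tau(E_{j_{l+1}}f(n))$, and
$\sum_I|I|\alpha_I\le K\|f\|_1$. Apply Lemma~\ref{lem:sampling} to every monomial
of $1-vv^*$ on every $I$. With \eqref{eq:lifted-trace}, this gives
\[
  \tau(\iota(1-vv^*))\le\tau(1-vv^*)+2^r4^{-r}K\|f\|_1\le17\|f\|_1.
\]

Let $V:=\iota v$ and $e'':=\1_{[1/2,1]}(VV^*)$. Then $\tau(1-e'')\le34\|f\|_1$
and $e''\le2VV^*$. By \eqref{eq:certificate},
\[
  \|(\iota Y_m)^{1/2}e''\|_\infty^2\le2\|(\iota Y_m)^{1/2}V\|_\infty^2\le2.
\]
Finally, put $e:=e''\wedge\bigwedge_m(q_m\wedge\iota e_m)$. Then
$\tau(e^\perp)\le37\|f\|_1$, and \eqref{eq:oscillation} gives
\[
  e(\iota X_{j,m})e\le4e(1+\iota U_m)e=4e(1+\iota Y_m)e\le12e,
  \qquad j_m\le j\le j_{m+1}.\qedhere
\]
\end{proof}

\section{Bilateral almost uniform convergence}\label{sec:bau}

We use the following part of \cite[Theorem~1.1]{HW}: for every $x\in L_2(\Ncal)$,
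the sequence $A_N(x)$ converges b.a.u.\ to an element of $L_2(\Ncal)$.

\begin{proof}[Proof of the convergence assertion in Theorem~\ref{thm:main}]
We may assume $x\ge0$. Then $x_i:=x\1_{[1/i,i]}(x)$ lies in $L_1\cap L_2$, so
$A_N(x_i)$ converges b.a.u., and hence in measure, to some $y_i$. By Fatou's
lemma, $y_i\in L_1$ and $\|y_i-y_k\|_1\le\|x_i-x_k\|_1$. Thus $y_i$ converges in
$L_1$ to some $y$. By dominated convergence, $\tau(\Phi((x-x_i)/\lambda))\to0$
for every $\lambda>0$.

Let $\varepsilon>0$. For each $k\ge1$, use \eqref{eq:main}, Chebyshev's
inequality and the convergence of $A_N(x_i)$ to choose an index $i$ and a
projection $e_k$ such that $\tau(e_k^\perp)<2^{-k}\varepsilon$ and
\[
  \sup_N\|e_kA_N(x-x_i)e_k\|_\infty+\|e_k(y-y_i)e_k\|_\infty\le\frac1k,
  \qquad
  \lim_N\|e_k(A_N(x_i)-y_i)e_k\|_\infty=0.
\]
Then $e:=\bigwedge_ke_k$ satisfies $\tau(e^\perp)<\varepsilon$ and
$\|e(A_N(x)-y)e\|_\infty\to0$. In the commutative case the same argument applies
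with $\Phi_0$.
\end{proof}

\begin{remark}\label{rem:strong}
Let $r>1$. We have $\Phi(t)\le C_rt^r$ for $t\ge1$, and
$x\le\lambda+x\1_{(\lambda,\infty)}(x)$ for $x\ge0$. So \eqref{eq:main} implies
that $(A_N)$ is of weak type $(r,r)$. The Marcinkiewicz theorem of Junge and Xu
\cite[Theorem~3.1]{JX} then gives back the strong maximal inequality of \cite{HW}
for all $1<r<\infty$.
\end{remark}

\section{Divergence below the critical exponent}\label{sec:lower}

In this section all functions are scalar. On $\Z$ we write
$A_Nf(n):=\pi(N)^{-1}\sum_{p\le N}f(n-p)$, and $\exp_T$ is the $T$-fold iterate
of the exponential. Theorem~\ref{thm:lower} rests on the following periodic
examples.

\begin{proposition}\label{prop:periodic}
Let $K$ be a sufficiently large multiple of $4$, and let $D\ge K$ be an integer.
There is a periodic function $f\colon\Z\to[0,\infty)$, with period coprime to
$D$, such that
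\[
  \E f\le3,\qquad f\le\exp_{K^{3K/4}}(D),
\]
and $\sup_NA_Nf\ge K/16$ on a set of density at least $1/2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $B_K:=\exp_{K^{3K/4}}(K^2)$. For large $K$ we have $\ell(B_K)\le K\log K$.
The function $u/\log(\e u)$ increases for $u\ge1$, so $\Theta(B_K)=o(K)$.

We choose functions $f_i$ with periods $P_i$ inductively. Take an admissible
$K_i\ge\max(i,P_1\cdots P_{i-1})$ with $3i\,\Theta(B_{K_i})\le2^{-i}K_i$. Apply
Proposition~\ref{prop:periodic} with $K=K_i$ and
$D=K_iP_1\cdots P_{i-1}\le K_i^2$. The periods $P_i$ are pairwise coprime. Hence
the rotation $x\mapsto x-(1,1,\dots)$ of $\prod_i\Z/P_i\Z$ is ergodic.

Put $g_i(x):=iK_i^{-1}f_i(x_i)$ and $f:=\sup_ig_i$. Then
$\int g_i\Theta(g_i)\le2^{-i}$. In particular $g_i\to0$ almost everywhere, so the
supremum is attained and $\int f\,\Theta(f)\le1$. The events
$\{\sup_NA_Ng_i\ge i/16\}$ are independent and have probability at least $1/2$.
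Almost every point lies in infinitely many of them. Since each $A_Nf$ is finite
almost everywhere, $\limsup_NA_Nf=\infty$ almost everywhere.
\end{proof}

\subsection{Locally periodic minorants}

For a $Q$-periodic function $h$, put
\[
  \Ucal_Qh(n):=\frac1{\vphi(Q)}\sum_{u\in(\Z/Q\Z)^\times}h(n-u).
\]
We say that $f\ge0$ \emph{reaches $\lambda$ at $n$, with parameters $(D,M)$}, if
there are an integer $Q\ge1$ coprime to $D$ and a $Q$-periodic function $h\ge0$
such that
\[
  DQ\le M,\qquad f\ge h\ \text{ on }[n-\e^{DQ},n],\qquad \Ucal_Qh(n)\ge\lambda.
\]
By the Siegel--Walfisz theorem, if $N$ is large and $Q\le\log N$, then every
reduced class modulo $Q$ contains at least $\pi(N)/(2\vphi(Q))$ primes up to $N$.
Take $N=\lfloor\e^{DQ}\rfloor$. We see that, once $D$ exceeds an absolute
constant,
\begin{equation}\label{eq:reach}
  f\text{ reaches }\lambda\text{ at }n
  \quad\Longrightarrow\quad \sup_NA_Nf(n)\ge\lambda/2.
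\end{equation}

Fix a large $K$, and put $b_r:=(1+3/K)^r$ for $0\le r\le K/4$. Thus
$1\le b_r\le3$. For $K\le D\le M$, we say that $f$ has \emph{type}
$(r,\beta,D,M)$ if the following hold:
\begin{itemize}
\item $0\le f\le M$, and $f$ has a period that is at most $M$ and coprime to $D$;
\item $\E f=b_r$;
\item $f$ reaches $r/2$, with parameters $(D,M)$, outside a set of density at
most $\beta$.
\end{itemize}
Let $\mathrm H(r)$ be the statement that, for every integer $D\ge K$, there is a
function of type $(r,2r/K,D,\exp_{T_r}(D))$, where $T_r:=K^{3r}$.

\subsection{The recursive step}

The next lemma takes the mass of $f$ off a thickened set $S$ of reduced residues.
It then inserts a function of the previous generation, which the averages at
points of $S$ detect at much larger scales. At those scales they also pick up the
mean of what is left of $f$. This is the source of the gain.

\begin{lemma}\label{lem:step}
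Let $r+1\le K/4$, and assume $\mathrm H(r)$. Let $f$ have type $(r+1,\beta,D,M)$.
Then there are $\sigma\in[1/(2K),2/K]$ and a function of type
$(r+1,\beta',D,\exp_{T_r+5}(M))$, where
\[
  \beta'=(1-\sigma)\beta+\sigma\frac{2r}K+K^{-3}.
\]
\end{lemma}

\begin{proof}
Put $z:=\e^{2M}$ and $\delta:=\e^{-M/2}$. Since $M\ge K$ is large,
$3\delta\le K^{-3}$. Let $Q$ be the product of the consecutive primes above $z$,
stopped as soon as $\rho:=\vphi(Q)/Q\le1/z$. Then $\rho\ge1/(2z)$ and $(Q,D)=1$.
By Mertens' theorem, the largest prime used has logarithm $O(z\log z)$. Hence
$DQ\le\exp_4(M)$.

Let $L:=\lceil1/(K\rho)\rceil$ and $\eta:=\rho L$. Then $L\le z$ and
$1/K\le\eta\le2/K$. Define
\[
  w(n):=\#\{0\le l<L:(n-l,Q)=1\},\qquad S:=\{w\ge1\},
\]
and let $\sigma$ be the density of $S$. All prime factors of $Q$ exceed $L$, so
$\E w=\eta$ and $\E w(w-1)=L(L-1)\prod_{p\mid Q}(1-2/p)\le\eta^2$. From
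$w-\binom w2\le\1_S\le w$ we get
\begin{equation}\label{eq:sigma}
  (1-1/K)\eta\le\sigma\le\eta.
\end{equation}

Let $F$ be the $Q$-periodic function equal to $f\1_{S^c}$ on $[1,Q]$. The set
$[1,Q]\setminus S$ is a union of at most $\vphi(Q)$ maximal intervals, because
each of them is followed by an integer coprime to $Q$. So, for any function $u$
with values in $[0,M]$ and period at most $M$,
\begin{equation}\label{eq:equi}
  \Bigl|\frac1Q\sum_{n\in[1,Q]\setminus S}u(n)-(1-\sigma)\E u\Bigr|
  \le\rho M^2\le\delta.
\end{equation}
In particular $|\E F-(1-\sigma)b_{r+1}|\le\delta$, and $\E F\ge3/4$. The operator
$\Ucal_Q$ multiplies each nontrivial character modulo $Q$ by a number of absolute
value at most $1/(z-1)$. By Parseval's identity and Chebyshev's inequality,
\begin{equation}\label{eq:bonus}
  \Ucal_QF\ge1/2\quad\text{outside a set of density at most }
  16M^2/(z-1)^2\le\delta.
\end{equation}

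Next let $G:=\vphi(Q)\1_{[0,L)+Q\Z}$, so that $\E G=\eta$ and $\Ucal_QG=w$. By
$\mathrm H(r)$, there is a function $g$ of type $(r,2r/K,DQ,M')$, where
$M':=\exp_{T_r}(DQ)\le\exp_{T_r+4}(M)$. Its period is coprime to $Q$, so
$\E(Gg)=\eta b_r$. By \eqref{eq:sigma}, $\sigma b_{r+1}\ge\eta b_r+K^{-2}$.
Therefore
\[
  \E(F+Gg)\le(1-\sigma)b_{r+1}+\delta+\eta b_r\le b_{r+1}.
\]
Choose $c\in[0,3]$ so that $f':=F+Gg+c$ has mean $b_{r+1}$. This function is
bounded by $\e^{M'}$, and it has a period that is at most $\e^{M'}$ and coprime
to $D$. It remains to see where it reaches $(r+1)/2$.

Let $n\in[1,Q]$ be such that $[n-\e^M,n]$ does not meet $S$. Since $1\in S$, this
interval lies in $[1,Q]$, and $F=f$ on it. So $F$ reaches $(r+1)/2$ at $n$
whenever $f$ does. The condition on $n$ excludes at most
$\vphi(Q)\e^M\le\delta Q$ points of $[1,Q]\setminus S$. Apply \eqref{eq:equi} to
the indicator of the exceptional set of $f$. As $F$ is $Q$-periodic and
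$f'\ge F$, the exceptional points of $f'$ in $S^c$ have density at most
$(1-\sigma)\beta+2\delta$.

Now let $n\in S$ satisfy $\Ucal_QF(n)\ge1/2$. Suppose that $g$ reaches $r/2$ at
$n$, by means of a modulus $Q'$ and a function $h$. Then $QQ'$ is coprime to $D$,
we have $DQQ'\le M'$, and $f'\ge F+Gh$ on $[n-\e^{DQQ'},n]$. By the Chinese
remainder theorem,
\[
  \Ucal_{QQ'}(F+Gh)(n)=\Ucal_QF(n)+w(n)\,\Ucal_{Q'}h(n)\ge\frac{r+1}2.
\]
The set $S$ and the exceptional set of $g$ have coprime periods. With
\eqref{eq:bonus}, this shows that the exceptional points of $f'$ in $S$ have
density at most $2r\sigma/K+\delta$. Adding the two densities proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:periodic}]
The constant function $1$ gives $\mathrm H(0)$. Assume $\mathrm H(r)$, with
$r+1\le K/4$, and let $D\ge K$. The constant function $b_{r+1}$ has type
$(r+1,1,D,D)$. Starting from it, apply Lemma~\ref{lem:step} $K^2$ times. With
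$\beta_*:=(2r+1)/K$, each application gives
\[
  \beta'-\beta_*=(1-\sigma)(\beta-\beta_*)-\frac\sigma K+K^{-3}
  \le\Bigl(1-\frac1{2K}\Bigr)(\beta-\beta_*)_+.
\]
The final exceptional density is thus at most $\beta_*+\e^{-K/2}\le2(r+1)/K$. The
number of exponentials used is $K^2(T_r+5)\le T_{r+1}$. This proves
$\mathrm H(r+1)$. The proposition follows from $\mathrm H(K/4)$ and
\eqref{eq:reach}.
\end{proof}

\end{document}
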